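# The Third and Fifth Painlevé Equations: Arithmetic Nature of the Branching Parameter at the Regular Singular Point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any version of the third or fifth Painlevé equation with rational formal exponents. We prove that if a solution has algebraic Cauchy data at one non-zero algebraic point, then its branching parameter at the origin is either rational or transcendental. The same alternative holds for the characteristic exponents of the Mathieu equation, and of the spheroidal wave equation of rational order, with algebraic parameters. In particular, the growth rate of Mathieu's equation is transcendental at every algebraic point of its instability regions.

## 1. Introduction

The degenerate third Painlevé equation reads
$$u''=\frac{(u')^2}{u}-\frac{u'}{\tau}+\frac{-8\varepsilon u^2+2ab}{\tau}+\frac{b^2}{u},\qquad \varepsilon=\pm1,\quad \varepsilon b>0.\tag{1.1}$$
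Kitaev and Vartanian [1, 2] classified the behaviour of its solutions as $\tau\to0$ in terms of monodromy data. Their classification is governed by the *branching parameter* $\rho$, defined through a Stokes multiplier by $\cos2\pi\rho=-\mathrm is_0^0/2$. The general solution is a series in $\tau$ and $\tau^{\pm4\rho}$. Similar descriptions for the other equations with a regular singular point go back to Jimbo [3].

A solution is usually specified by its Cauchy data, and this raises the question of which $\rho$ can be reached from algebraic data. For a linear equation over $\overline{\mathbb Q}$, the exponents at a regular singular point are algebraic. We show that the nonlinear answer is very different.

> *Let $\mathrm ia\in\mathbb Q$ and $b\in\overline{\mathbb Q}$. If $\tau_0\ne0$, $u(\tau_0)\ne0$ and $u'(\tau_0)$ are algebraic, then $\rho$ is rational or transcendental.*

Both alternatives occur. This statement is a case of Theorem 5.1, which covers all versions of the third and fifth Painlevé equations, as well as the Floquet exponents of the associated confluent Heun equations.

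To our knowledge, no transcendence theorem for these exponents was known, even for Mathieu's equation. The Schneider–Lang theorem [5] needs many algebraic points, and here there is only one. Siegel's method [4] and its geometric extension by Gasbarri [7] concern linear systems with solutions of $E$-function type. For connections of rank one, the transcendence theory of commutative algebraic groups applies; see Simpson [6].

Our starting observation is that the small-time expansion of the tau-function behaves like an $E$-function when the branching parameter is kept as a variable. Its decay over $\mathbb C$ exactly compensates for its denominators at small primes. This permits an auxiliary-function argument in which differential operators acting on the tau-function replace polynomials.

Several ingredients are borrowed.

- The expansion of the tau-function is that of Gamayun, Iorgov and Lisovyy [8], in the determinant form of Cafasso, Gavrylenko and Lisovyy [9].
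- Equation (3.9) is a confluent case of equations found by Suleimanov and Novikov [10, 11].
- The use of binomial polynomials to save factorials is Fel'dman's device.
- Appendix A uses Mahler's approximants [12], and Appendix B uses an adelic energy argument of the kind found in [13].

We do not determine when the rational alternative occurs. We also do not treat irrational formal exponents or the sixth Painlevé equation.

Section 2 defines the linear systems. Section 3 studies the tau-function, Section 4 constructs the auxiliary operator, and Section 5 proves the main theorem. Two independent lemmas are placed in the appendices. A reader who only wishes to apply the results needs Section 2, the statement of Theorem 5.1, and Section 6.

## 2. The Linear System and Its Isomonodromy Deformations

Fix monic polynomials **with rational roots**,
$$P_1(x)=\alpha_1x+\beta_1,\qquad P_2(x)=\gamma x^2+\alpha_2x+\beta_2,$$
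of degrees $d_1\in\{0,1\}$ and $d_2\in\{0,1,2\}$. Degree zero means the polynomial $1$. Let $M_0$ be an even common denominator of the roots, and put
$$\kappa=4-d_1-d_2\ge1,\qquad D=z\partial_z,\qquad \zeta=z-\gamma t\quad(t\neq0).$$
The $2\times2$ system
$$D\Psi=A\Psi,\qquad A=A_1z+A_0+A_{-1}/\zeta,\tag{2.1}$$
is called *admissible* if, with $y=-\det A_0$,
$$\begin{gathered}\operatorname{tr}A_0=\det A_{\pm1}=0,\qquad \operatorname{tr}A_1=\alpha_1,\qquad \operatorname{tr}A_0A_1=\beta_1,\\ \operatorname{tr}A_{-1}=\alpha_2t,\qquad \operatorname{tr}A_0A_{-1}=(\beta_2+\gamma y)t.\end{gathered}$$
Equivalently, $A$ satisfies the following local conditions, which are preserved by holomorphic invertible gauge transformations.

- **(∞)** As $z\to\infty$: $A=O(z)$, $\operatorname{tr}A=\alpha_1z+O(1/z)$ and $\det A=-\beta_1z+O(1)$.
- **(0)** If $\gamma=0$, the same relations hold as $z\to0$, with $z,\alpha_1,\beta_1$ replaced by $t/z,\alpha_2,\beta_2$. If $\gamma=1$, then $\det(x-A(0))=P_2(x)$, and $A$ has a simple pole at $t$ whose residue has eigenvalues $0,\alpha_2t$.

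The monodromy along a circle $|z|=\mathrm{const}>\gamma|t|$ has eigenvalues $\mathrm e^{\pm2\pi\mathrm i\sigma}$. We call $\sigma$ the *exponent* of the system. It is defined up to sign and modulo $\mathbb Z$. "Irrational" will mean "in $\mathbb C\setminus\mathbb Q$".

Put $r=\operatorname{tr}A_1A_{-1}$, $v=\operatorname{tr}A_1[A_0,A_{-1}]$ and $h=y+r$. The square $v^2$ is $-2$ times the Gram determinant of the traceless parts of the three matrices. This gives
$$v^2=\Delta:=4yr(r-\alpha_1\alpha_2t)-4\beta_1(\beta_2+\gamma y)tr+\big(\alpha_1(\beta_2+\gamma y)+\alpha_2\beta_1\big)^2t^2.\tag{2.2}$$

Let $\theta=t\,d/dt$. The isomonodromy deformation $\theta\Psi=-A_{-1}\Psi/\zeta$ is compatible with (2.1) when
$$\theta A_1=0,\qquad\theta A_0=[A_1,A_{-1}],\qquad\theta A_{-1}=A_{-1}+[A_0+\gamma tA_1,A_{-1}].\tag{2.3}$$
Consequently
$$\theta t=t,\qquad\theta y=-v,\qquad\theta r=r+v,\qquad\theta v=v+\tfrac12(\Delta_r-\Delta_y).\tag{2.4}$$
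The last formula follows by differentiating (2.2) when $v\not\equiv0$, which is the only case we need.

We have $r=th'$, $y=h-th'$ and $v=t^2h''$, so (2.2) is the Painlevé equation written for the Hamiltonian $h$. In the terminology of [14], its type is as follows.

| $(d_1,d_2)$ | $(0,0)$ | $(0,1),(1,0)$ | $(1,1)$ | $(0,2)$ | $(1,2)$ |
|---|---|---|---|---|---|
| type | III($D_8$) | III($D_7$) | III($D_6$) | degenerate V | V |

## 3. The Small-$t$ Expansion of the Tau-Function

### 3.1. The determinant representation

Let $2\sigma\notin\mathbb Z$ and $\sigma_3=\operatorname{diag}(1,-1)$. The model equations $(D^2-\sigma^2)\psi=zP_1(D)\psi$ and $(D^2-\sigma^2)\psi=(t/z)P_2(D)\psi$ have the respective solutions
$$z^{\pm\sigma}\sum_{n\ge0}\frac{\prod_{i=0}^{n-1}P_1(\pm\sigma+i)}{n!\,(1\pm2\sigma)_n}z^n,\qquad z^{\pm\sigma}\sum_{n\ge0}\frac{\prod_{i=0}^{n-1}P_2(\pm\sigma-i)}{n!\,(1\mp2\sigma)_n}\Big(\frac tz\Big)^n.\tag{3.1}$$
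Write the fundamental matrices with columns $(\psi,D\psi)^{\mathsf T}$ as $\Phi_\infty z^{\sigma\sigma_3}$ and $\Phi_0z^{\sigma\sigma_3}$. Their systems satisfy (∞) and (0), respectively. Moreover, $\det\Phi_\infty=-2\sigma\mathrm e^{\alpha_1z}$, and $\det\Phi_0$ equals $-2\sigma\mathrm e^{-\alpha_2t/z}$ for $\gamma=0$ and $-2\sigma(1-t/z)^{\alpha_2}$ for $\gamma=1$.

**Lemma 3.1.** *Let $\sigma$ be any value of the exponent of an admissible system, and suppose that it is irrational. Then, after a constant conjugation, the system has a fundamental solution $\Psi=\Phi z^{\sigma\sigma_3}$ with*
$$\Phi=G\Phi_\infty=\tilde G\Phi_0S,\qquad S=\operatorname{diag}(1,s),\quad s\ne0.\tag{3.2}$$
*Here $G^{\pm1}$ are holomorphic for $\gamma|t|<|z|\le\infty$, $G(\infty)=1$, and $\tilde G^{\pm1}$ are entire.*

*Proof.* First, there is no invariant line subbundle near $\infty$. Otherwise, in an adapted frame, $A$ is triangular with diagonal entries $a_iz+b_i+O(1/z)$, and (∞) gives
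$$a_1+a_2=\alpha_1,\qquad a_1a_2=b_1+b_2=0,\qquad a_1b_2+a_2b_1=-\beta_1.$$
This is impossible for $P_1=1$. For $d_1=1$ it gives $b_i=\pm\beta_1$, which makes $\sigma$ rational.

There is no invariant line subbundle over the interior of the circle either. For $\gamma=0$ the argument is the same. For $\gamma=1$ it would again make $\sigma$ rational, since the exponents at $0$ and $t$ are rational.

Now take a Floquet solution $\Phi z^{\sigma\sigma_3}$. Use $\Phi$ to glue the system outside the circle to $D-\sigma\sigma_3$ inside it. We obtain a connection with polar divisor of degree 3 on a bundle $\mathcal O(k)\oplus\mathcal O(-k)$. If $k\ge1$, the induced map $\mathcal O(k)\to\mathcal O(1-k)$ vanishes, so $\mathcal O(k)$ is invariant. Hence $k=0$.

Thus $\Phi=G\Phi'$, where $\Phi'z^{\sigma\sigma_3}$ solves a system with matrix $A_1'z+A_0'$. This matrix satisfies (∞), and $A_0'$ has eigenvalues $\pm\sigma$. So $A_0',A_1'$ have the same traces, determinants and trace of the product as the coefficient matrices of the first model. The latter have no common eigenvector, because $P_1(\pm\sigma)\ne0$. Therefore the two pairs are conjugate, and we may take $\Phi'$ to be $\Phi_\infty$ times a constant diagonal matrix.

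Interchanging the interior and the exterior gives the second factorization. Finally, rescale the columns of $\Phi$ and conjugate by $G(\infty)$. ∎

Let $\mathsf H_+$ and $\mathsf H_-$ be the spaces of $\mathbb C^2$-valued $L^2$ functions on the circle spanned by the vectors $z^me_\pm$ with $m\ge0$ and $m<0$, respectively. Let $\Pi_\pm$ be the projections onto them. The spaces $\Phi_\infty^{-1}\mathsf H_-$ and $(\Phi_0S)^{-1}\mathsf H_+$ are the graphs of the trace class operators
$$\mathsf a=-\Phi_\infty^{-1}\Pi_+\Phi_\infty:\mathsf H_-\to\mathsf H_+,\qquad \mathsf d=-(\Phi_0S)^{-1}\Pi_-\Phi_0S:\mathsf H_+\to\mathsf H_-.$$
By the standard Toeplitz criterion (see [9, §2]), the factorization (3.2) exists if and only if these graphs are complementary. This happens exactly when the *tau-function*
$$\mathcal T(t,\sigma,s)=\det(1-\mathsf{ad})=\sum_{I,J}\mathcal T_{IJ},\qquad \mathcal T_{IJ}=(-1)^{|I|}\det\mathsf a_{IJ}\det\mathsf d_{JI},$$
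is non-zero. The factors are then holomorphic in $(t,\sigma,s)$. Here $I$ and $J$ run over finite sets of equal size of indices $(m,\pm)$, with $m\ge0$ in $I$ and $m<0$ in $J$.

Each $\mathcal T_{IJ}$ is $t^js^n$ times an element of $\mathbb Q(\sigma)$, where
$$j=\sum_Im-\sum_Jm,\qquad n=|I_-|-|J_-|=|J_+|-|I_+|.$$
We call $j$ the *level*. Since $2j\ge|I_+|^2+|I_-|^2+|J_+|^2+|J_-|^2$, we have $|I|^2\le2j$ and $n^2\le j$. Thus
$$\mathcal T=\sum_{j\ge n^2}\mathcal T_{jn}(\sigma)t^js^n=1+O(t).\tag{3.3}$$
Put $Z_n=\mathcal T_{n^2,n}$. From now on,
$$\theta=t\partial_t+2\sigma s\partial_s,\qquad \Theta=\theta+\sigma^2.$$

Whenever $\mathcal T\ne0$, formula (3.2) defines an admissible matrix $A=D\Psi\,\Psi^{-1}$. Consider $B=\theta\Psi\,\Psi^{-1}$. By the first factorization, $B$ is holomorphic at $\infty$ and vanishes there. By the second, $A+B$ is entire. Hence $B=-A_{-1}/\zeta$, and (2.3) holds.

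Write CT for the constant term of a Laurent series on the circle. For an index $\iota=(m,\pm)$ put $x_\iota=\pm\sigma-m$. Put also $\nabla\phi(x)=\phi(x)-\phi(x-1)$.

**Lemma 3.2.** *For every polynomial $\phi$,*
$$\mathcal T\cdot\operatorname{CT}\operatorname{tr}\big(\Psi^{-1}\phi(D)\Psi\big)=\sum_{I,J}\mathcal T_{IJ}\Big(\phi(\sigma)+\phi(-\sigma)+\sum_J\nabla\phi(x_\iota)-\sum_I\nabla\phi(x_\iota)\Big).\tag{3.4}$$
*In particular, $\Theta\mathcal T=h\mathcal T$.*

*Proof.* The operator $\mathcal P=\Phi^{-1}\Pi_+\Phi$ projects onto the graph of $\mathsf d$ along the graph of $\mathsf a$. Its diagonal blocks are $(1-\mathsf{ad})^{-1}$ and $1-(1-\mathsf{da})^{-1}$. By Cramer's rule, $\mathcal T\cdot(\mathcal P-\Pi_+)_{\iota\iota}$ equals $-\sum_{I\ni\iota}\mathcal T_{IJ}$ if $m\geq0$, and $\sum_{J\ni\iota}\mathcal T_{IJ}$ if $m<0$.

Write $\Phi=\sum\Phi_{(k)}z^k$ and $\Phi^{-1}=\sum\bar\Phi_{(k)}z^k$, and let $\pi_k^\pm$ be the diagonal entries of $\bar\Phi_{(-k)}\Phi_{(k)}$. Then $\mathcal P_{\iota\iota}=\sum_{k\ge-m}\pi_k^\pm$. The constant term in (3.4) is $\sum_{k,\pm}\pi_k^\pm\phi(k\pm\sigma)$. Summation by parts gives (3.4).

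For $\phi=x^2$, the left-hand side is $\mathcal T\operatorname{CT}\operatorname{tr}A^2=2h\mathcal T$. The right-hand side is $2\Theta\mathcal T$, because $\theta\mathcal T_{IJ}=(\sum_Jx_\iota-\sum_Ix_\iota)\mathcal T_{IJ}$. ∎

**Lemma 3.3.**

1. *The rational functions $Z_n$ have no irrational zeros or poles.*
2. *Put $\hat s=t^2sZ_1(\sigma)Z_{-1}(\sigma+1)$. Then $y,r,v$ take the same values at $(t,\sigma,s)$ and $(t,\sigma+1,\hat s)$, and*
$$\mathcal T(t,\sigma,s)=tsZ_1(\sigma)\,\mathcal T(t,\sigma+1,\hat s).\tag{3.5}$$
3. *Suppose that $\sigma$ is irrational and $\mathcal T\ne0$. Then, for fixed $t$, the surface (2.2) is smooth at the corresponding point, and $(\sigma,s)$ are local coordinates on it.*

*Proof.* Let $\sigma$ be irrational, $\mathcal T(t,\sigma,s)\ne0$ and $n\in\mathbb Z$. Apply Lemma 3.1 to the same system with the value $\sigma+n$ of the exponent. We obtain a point $(t,\sigma+n,s_n)$ that defines a conjugate matrix. By (2.3) and Lemma 3.2, there is $c_n\ne0$ such that, for all $x$,
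$$\mathrm e^{(\sigma+n)^2x}\,\mathcal T(t\mathrm e^x,\sigma+n,s_n\mathrm e^{2(\sigma+n)x})=c_n\,\mathrm e^{\sigma^2x}\,\mathcal T(t\mathrm e^x,\sigma,s\mathrm e^{2\sigma x}).\tag{3.6}$$
By (3.3), each side is a Dirichlet series with distinct exponents whose real parts tend to $+\infty$. So we may compare coefficients. The exponent $(\sigma+n)^2$ gives $1=c_nZ_n(\sigma)t^{n^2}s^n$. For $n=1$, the exponent $\sigma^2$ gives $tZ_{-1}(\sigma+1)=c_1s_1$. This proves (1) and, by continuity, (2).

From $\Theta\mathcal T=h\mathcal T$, $r=\theta h$ and $v=\theta r-r$ we obtain
$$y=\sigma^2+O(t),\qquad r=r_1t+O(t^2),\qquad v=v_1t+O(t^2),\qquad v_1=2\sigma s\partial_sr_1.\tag{3.7}$$
The coefficient of $s$ in $r_1$ is $(1+2\sigma)^2Z_1$, so $v_1\ne0$ and (2.4) holds.

At a singular point of the surface, $v=\Delta_y=\Delta_r=0$. Since $\Delta$ is homogeneous in $(t,r)$, the trajectory of (2.4) through such a point has $y$ constant and $r$ proportional to $t$. All exponents on the right of (3.6) would then differ by integers. But both $\sigma^2$ and $(\sigma+1)^2$ occur. So the point is smooth.

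Let $\mathcal J=s(y_\sigma r_s-y_sr_\sigma)$. From (2.2) and (2.4),
$$\theta\mathcal J=\mathcal J\big(1+(\Delta_r-\Delta_y)/2v\big),$$
so $\theta(\mathcal J/v)=0$. By (3.7), $\mathcal J/v\in1+t\,\mathbb Q(\sigma,s)[[t]]$. For $j\ge1$, the operator $j+2\sigma s\partial_s$ annihilates no non-zero rational function of $s$. Hence $\mathcal J=v$, that is, $dy\wedge dr/v=d\sigma\wedge ds/s$. The form on the left is holomorphic and non-vanishing at smooth points, and (3) follows. ∎

### 3.2. Estimates of the coefficients

For a prime $p$, let $|\cdot|_p$ be the Gauss norm on $\mathbb Q(\sigma)$. For $x\in\mathbb Z$, put $|f|_{p,x}=|f(x+p\sigma)|_p$.

**Lemma 3.4.** *Let $g(\sigma)t^js^n$ be one of the terms $\mathcal T_{IJ}$, or a sum of distinct such terms. Then:*

1. *$g=O(\sigma^{Cj})$ at infinity. Its poles lie at points $2\sigma=i\in\mathbb Z$ with $|i|\le j$, and have order at most $\min(6\sqrt j,\,4j/|i|)$.*
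2. *$|g(\sigma)|\le C^{j+N^2}N^{-\kappa j}$ if $N\geq1$, $|\sigma|\le2N$ and $\operatorname{dist}(2\sigma,\mathbb Z)\ge\delta$.*
3. *$\log_p|g|_{p,x}\le\kappa j/p+Cj/p^2+C\sqrt j$ for all $p$ and $x$.*
4. *$|g|_p\le1$ if $p>\max(j,M_0)$.*

*The constant $C$ depends only on $P_1,P_2$ and, in (2), on $\delta$.*

*Proof.* Consider the $m$th coefficient of $\Phi_\infty^{\pm1}$ in $z$, or of $\Phi_0^{\pm1}$ in $t/z$. Let $d=d_1$ or $d_2$ accordingly. By (3.1) and the determinant formulae, the entries of this coefficient have the following properties.

- They are $O(\sigma^{C(m+1)})$ at infinity, and have at most simple poles, at $2\sigma=i$ with $|i|\le m$.
- In the region of (2), they are at most $C^{m+N}m!^{\,d-2}$, and hence at most $C^{m+N}N^{-(2-d)m}$. Indeed, $|(1\pm2\sigma)_m|\ge m!/C^{m+1}$, and each root of $P_i$ contributes at most $C^{m+N}m!$ to the numerator.
- Their norms $|\cdot|_{p,x}$ are at most $p^{(2-d)m/p+Cm/p^2+C}$. Indeed, $|m!|_p\ge p^{-m/(p-1)}$, and for $p\nmid M_0$ a product of $m$ consecutive linear factors has norm $p^{-m/p+O(1)}$. The primes dividing $M_0$ are covered by enlarging $C$.
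- Their Gauss norms are at most 1 for $p>\max(m,M_0)$.

An entry of $\mathsf a$ or $\mathsf d$ that links Fourier indices differing by $e\geq1$ is a sum of $O(e)$ products of two such entries, whose indices $m$ add up to $e$. Each of the two minors in $\mathcal T_{IJ}$ is a sum of $|I|!$ products of $|I|\le\sqrt{2j}$ entries, whose numbers $e$ add up to $j$. There are at most $C^j$ pairs $(I,J)$ of level $j$. Multiplying the bounds and using $N\sqrt j\le N^2+j$ proves all four claims. ∎

Give $t,\Theta,\sigma$ the *weights* $\kappa,2,1$. Put $\phi_m(x)=x(x-1)\cdots(x-m+1)$.

**Lemma 3.5.** *For each $l\ge0$ there is an operator $\mathcal A_l(t,\Theta)$ with the following properties. It has weight at most $2l$, its coefficients lie in $(2l)!^{-1}\mathbb Z[1/M_0]$, and it equals $2\Theta^l$ plus terms of lower order in $\Theta$. Every coefficient $g$ of level $j$ in $\mathcal A_l\mathcal T$ satisfies*
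$$\log_p|g|_{p,x}\le(\kappa j-2l)/p+Cj/p^2+C\sqrt j+1.\tag{3.8}$$

*Proof.* Let $U=\Psi(z)\Psi(z')^{-1}$ and $k=\operatorname{tr}U$. Primes will refer to the variable $z'$. From $B=-A_{-1}/\zeta$ we get
$$(D+D'+\theta)k=(z-z')\operatorname{tr}A_1U,\qquad \theta k=\frac{z-z'}{\zeta\zeta'}\operatorname{tr}A_{-1}U.$$
Also,
$$D^2k=\operatorname{tr}\big((DA)U\big)+(\operatorname{tr}A)Dk-(\det A)k,\qquad -\det A=\frac z\zeta(h-\alpha_1\alpha_2t)+\beta_1z+\frac{\beta_2t}\zeta.$$
Therefore $\mathcal K=\mathcal Tk$ satisfies
$$D^2\mathcal K-\frac z{z-z'}(D+D')\mathcal K=\Big[\frac z\zeta(\Theta-\alpha_1\alpha_2t)+zP_1(D)+\frac t\zeta(\alpha_2D+\beta_2)\Big]\mathcal K.\tag{3.9}$$

Put $z=z'(1+x)$ and $\mathcal K=\sum\mathcal K_m(z')x^m$. Then $D=(1+x)\partial_x$ and $D+D'=z'\partial_{z'}$, while $\mathcal K_0=2\mathcal T$ and $\mathcal K_1=\mathcal T\operatorname{tr}A(z')$. Expand $1/\zeta$ in powers of $t/z$, and give $z'$ the weight $2-d_1$.

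The coefficient of $x^{m-2}$ in (3.9) expresses $m(m-1)\mathcal K_m$ through the earlier $\mathcal K_i$. The operator applied to $\mathcal K_{m-1}$ has weight at most 1 and does not contain $\Theta$. The remaining operators have weight at most 2. By induction, $\mathcal K_m$ is obtained from $\mathcal T$ by an operator of weight at most $m$, with coefficients in $(m!(m-1)!)^{-1}\mathbb Z[1/M_0]$. For $m=2l$, its term of highest order is $2(z'/\zeta')^l\Theta^l/(2l)!$.

Let $\mathcal A_l$ be $(2l)!$ times the constant term in $z'$ of this operator. Since $\phi_m(D)=z^m\partial_z^m$, the function $\mathcal A_l\mathcal T$ is given by (3.4) with $\phi=\phi_{2l}$. For every integer $i$ we have $|\phi_{2l}(\pm\sigma+i)|_{p,x}\le p^{1-2l/p}$. Lemma 3.4(3) now gives (3.8). ∎

## 4. The Auxiliary Operator

Fix $\lambda\in(0,1)$. Let $N$ be a large integer and $L=\lfloor\lambda N^2\rfloor$. The constants denoted by $C$ may change from line to line, but never depend on $N$. We consider operators with rational coefficients
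$$\mathcal L=\sum_{\kappa i+2l+m\le L}c_{ilm}\,t^i\Theta^l\sigma^m,\qquad \mathcal L^{[k]}=\sum\binom mk c_{ilm}\,t^i\Theta^l\sigma^{m-k},$$
and put
$$F_k=\mathcal L^{[k]}\mathcal T=\sum F_{k;jn}(\sigma)t^js^n,\qquad o_k=\operatorname{ord}_tF_k.$$

Suppose that
$$|c_{ilm}|\le HN^{L-\kappa i-2l-m}.\tag{4.1}$$
For $|\sigma|\le2N$, the eigenvalues of $\Theta$ at levels up to $j$ are $O(N^2+j)$. So, in the region of Lemma 3.4(2),
$$|F_{k;jn}(\sigma)|\le HC^{j+N^2}N^{L-\kappa j}.\tag{4.2}$$

Use (2.4) to define polynomials $h_l=(\theta+h)^l1\in\mathbb Z[1/M_0][t,y,r,v]$. Then $\Theta^l\mathcal T=h_l\mathcal T$. Hence the polynomial $f=\sum c_{ilm}t^ih_l\xi^m$ satisfies
$$\mathcal T\cdot f(t,y,r,v;\xi)=\sum_k(\xi-\sigma)^kF_k.\tag{4.3}$$

The next lemma removes the distant poles and the large primes from a leading coefficient. For an integer $w$, put
$$E_{j,w}=\prod_{|i|\le w+1}(2\sigma-i)^{\lfloor\min(6\sqrt j,\,4j/|i|)\rfloor}.$$

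**Lemma 4.1.** *Let $w$ be large in terms of $P_1,P_2$. Suppose that $F_{k';j'n'}=0$ whenever $j'+wk'<j+wk$. Then $R=E_{j,w}F_{k;jn}$ is a polynomial of degree at most $\deg E_{j,w}+L+Cj$. It is $p$-integral for every prime $p>w+1$ at which $\mathcal L$ is integral.*

*Proof.* Consider either the order at $2\sigma=i$ with $|i|>w+1$, or the $p$-adic Gauss valuation for such a prime. Take its Gauss extension to $\mathbb Q(\sigma,s)$. In view of Lemma 3.4(1), it suffices to show that $F_{k;jn}$ is integral for this valuation.

By Lemma 3.4, the coefficients of $\mathcal T$ up to level $w+1$ are integral. So are the truncations $y^*$ and $r^*/t$ of $y$ and $r/t$ modulo $t^{w+1}$. Let $v^*=v_1t+\cdots$ be the square root of $\Delta(t,y^*,r^*)$. It is integral too, since $2v_1$ is a unit when $w$ is large. Thus $f(t,y^*,r^*,v^*;\sigma+\delta)$ is an integral series in $t$ and a new variable $\delta$.

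By (3.7), the Jacobian of $(\sigma,s)\mapsto(\sigma^2,r_1)$ is non-zero. The formal inverse function theorem gives series $\sigma^*=\sigma+O(t^{w+1})$ and $s^*=s+O(t^{w+1})$ at which $y,r,v$ become $y^*,r^*,v^*$. By (4.3), our integral series equals
$$\mathcal T(t,\sigma^*,s^*)^{-1}\sum_k(\delta+\sigma-\sigma^*)^kF_k(t,\sigma^*,s^*).$$
Give $t$ and $\delta$ the degrees $1$ and $w$. By hypothesis, there are no terms of degree below $j+wk$. Therefore the coefficient of $t^j\delta^k$ is exactly $\sum_nF_{k;jn}s^n$, and it is integral. ∎

Given $Y>0$, define multiplicative functions on $\mathbb Q[\sigma]$ by
$$\|R\|_p=\prod_{x=0}^{p-1}|R|_{p,x}^{1/p}\quad(p\le Y),\qquad \|R\|_p=|R|_p\quad(p>Y).$$
Factoring over $\mathbb C_p$ shows that, if $R$ has degree $d$ and leading coefficient $c$, then
$$\|R\|_p\ge|c|_p\,p^{-d/p}\quad(p\le Y),\qquad\|R\|_p\ge|c|_p\quad(p>Y).\tag{4.4}$$
The number $Y$ will be a constant multiple of $N$. The estimates of Mertens and Chebyshev then give
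$$\sum_{p\le Y}\frac{\log p}p=\log N+O(1),\qquad\sum_{p\le Y}\log p=O(N).\tag{4.5}$$

**Proposition 4.1.** *There is an integer $\Lambda$ with the following property. For all large $N$, with $Y=2\Lambda N$, there exist an operator $\mathcal L$ and an integer $j_*\in[N^2/2,\,CN^2]$ such that:*

1. *$L!\,c_{ilm}\in\mathbb Z$, and (4.1) holds with $H=C^{N^2}$.*
2. *$o_0=j_*$, and $o_k\ge j_*-\Lambda Nk$ for all $k$.*
3. *With $E=E_{j_*,\Lambda N}$, every $R=EF_{0;j_*n}$ is a polynomial of degree $O(N^2)$, and*
$$N^{L-\kappa j_*}\max_{|\sigma|\le2N}|E|\cdot\prod_p\|R\|_p\le C^{N^2}.$$

*Proof.* **Choice of constants.** The number $\mathcal N$ of monomials in $\mathcal L$ is at least a positive constant times $\lambda^3N^6$. For an integer $\Lambda_0$, consider all quadruples $(j,k,n,d)$ such that $j+\Lambda_0Nk<N^2$, $n^2\le j$, and $d\geq0$ does not exceed the degree bound of Lemma 4.1 for $w=\Lambda_0N$. That bound is $O(N^2\log2\Lambda_0)$. So for $N\ge\Lambda_0$ there are $O(N^6\Lambda_0^{-1}\log2\Lambda_0)$ quadruples, with a constant depending only on $P_1,P_2$. Fix $\Lambda_0$ so that there are at most $\mathcal N/2$ of them. Put $\Lambda=20\Lambda_0^3$.

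**A lattice of operators.** Define a lattice $\Gamma$ by its $p$-adic completions. For $p\le Y$ with $p\nmid M_0$, take the $\mathbb Z_p$-span of
$$p^{\lceil(L-\kappa i-2l-m)/p\rceil}\;t^i\mathcal A_l\,\phi_m(\sigma),\qquad \kappa i+2l+m\le L.$$
For all other $p$, take the $\mathbb Z_p$-span of the monomials. The operators in $L!\,\Gamma$ have integer coefficients. The changes of basis are triangular, so by (4.5) the covolume of $\Gamma$ is at most $\prod_{i,l,m}C^{N^2}N^{L-\kappa i-2l-m}$.

We have $|\phi_m^{(k)}/k!|_{p,x}\le p^{k+1-m/p}$. Together with (3.8), this gives, for $\mathcal L\in\Gamma$ and $p\le Y$ with $p\nmid M_0$,
$$\log_p|F_{k;jn}|_{p,x}\le(\kappa j-L)/p+Cj/p^2+C\sqrt j+k+2.$$

Now let $j=O(N^2)$, $k=O(N)$ and $w\in\{\Lambda_0N,\Lambda N\}$. The primes dividing $M_0$ contribute at most $C^{N^2}$. The polynomial $E_{j,w}$ has $O(N^2)$ linear factors, and each of them satisfies
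$$\max_{|\sigma|\le2N}|2\sigma-i|\cdot\prod_{p}\|2\sigma-i\|_p\le C.$$
Put $X=N^{L-\kappa j}\max_{|\sigma|\le2N}|E_{j,w}|$. By (4.5), whenever Lemma 4.1 applies to $\mathcal L\in\Gamma$,
$$\|R\|_p\le X_p\ \text{ for all }p,\qquad X\prod_pX_p\le C^{N^2}.\tag{4.6}$$
Here the numbers $X_p$ do not depend on $\mathcal L$, and $X_p=1$ for $p>Y$.

If (4.1) also holds, then (4.2) on the circle $|\sigma|=N+\frac14$ gives $\max_{|\sigma|\le N}|R|\le HC^{N^2}X$. Suppose that $\deg R\le d=O(N^2)$. The coefficient of $\sigma^d$ then has absolute value at most $HC^{N^2}XN^{-d}$, and its $p$-adic norms are bounded by (4.4) and (4.6). By (4.5), it has at most $HC^{N^2}$ possible values.

**The box principle.** By Blichfeldt's lemma, $\Gamma$ contains a set of at least $(H/C^{N^2})^{\mathcal N}$ operators whose differences satisfy (4.1). Order the quadruples by increasing $j+\Lambda_0Nk$, then by $k$ and $n$, and then by decreasing $d$. Treat them one at a time.

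Suppose that all earlier coefficients vanish for all differences in the current set. Then Lemma 4.1 applies to these differences, and the next coefficient divides the set into at most $HC^{N^2}$ classes. Keep the largest class. There are at most $\mathcal N/2$ steps, so for $H=C^{4N^2}$ at least two operators survive. Their difference $\mathcal L\ne0$ satisfies
$$o_k\ge N^2-\Lambda_0Nk\qquad\text{for all }k.\tag{4.7}$$

**Choice of a leading term.** Write $\mathcal L=t^iQ(\Theta,\sigma)+O(t^{i+1})$ with $Q\ne0$. Since $\deg_\Theta Q\le L/2$, there is $n\in[1,2\Lambda_0N]$ such that $\Theta-(\sigma+n)^2$ divides $Q$ with exact multiplicity $k_1\le N/(4\Lambda_0)$. The coefficient of $t^{i+n^2}s^n$ in $F_{k_1}$ is
$$Q^{[k_1]}\big((\sigma+n)^2,\sigma\big)\,Z_n(\sigma)\ne0.$$
Hence $o_{k_1}\le5\Lambda_0^2N^2$.

Let $k_*$ minimize $o_k+\Lambda Nk$. Comparison with $k_1$ gives $k_*\le N/(2\Lambda_0)$ and $o_{k_*}\le CN^2$. Then (4.7) gives $o_{k_*}\ge N^2/2$. Lemma 4.1 and (4.6) apply with $w=\Lambda N$, $k=k_*$ and $j=j_*:=o_{k_*}$. The operator $\mathcal L^{[k_*]}$ has all the required properties. ∎

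## 5. Transcendence of the Exponent: The General Case

**Theorem 5.1.** *Let (2.1) be an admissible system. Suppose that $t\ne0$, $y$ and $r$ are algebraic; equivalently, that $t$, $h(t)$ and $h'(t)$ are algebraic. Then its exponent is rational or transcendental.*

*Proof.* Denote the given value of $t$ by $t_0$, and assume that the exponent $\sigma_0$ is an irrational algebraic number. Let $d$ be the degree of the number field generated by $\sigma_0$ and the given values of $t,y,r,v$. Take $\lambda=1/(200d)$. Let $\mathcal L$ be given by Proposition 4.1, let $f$ be as in (4.3), and put $\mu=\lfloor N/(4\Lambda)\rfloor$.

**Step 1: shifts of the exponent.** By Lemma 3.1, the system corresponds to a point $(t_0,\sigma_0,s_0)$ with $\mathcal T\ne0$. Fix a small closed polydisc $\mathcal U$ around this point. By Lemma 3.3, we may assume the following on $\mathcal U$:

- $\mathcal T\ne0$, and $(t,\sigma,s)$ are coordinates on the hypersurface (2.2);
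- $\sigma+\mathbb Z$ stays away from $\frac12\mathbb Z$ and from the zeros and poles of $Z_{\pm1}$.

Let $\epsilon>0$ be a small constant, and let $\nu$ be an integer with $0\le\nu\le\epsilon N$. Iterating Lemma 3.3(2), we represent the same $(t,y,r,v)$ by a point $(t,\sigma+\nu,s_\nu)$. Since $Z_{\pm1}$ are rational functions, we have on $\mathcal U$, for large $N$,
$$|s_\nu|^{\pm1}\le N^{C_1\epsilon N},\qquad|\mathcal T(t,\sigma+\nu,s_\nu)|^{-1}\le N^{C_1\epsilon N^2}.\tag{5.1}$$
The constant $C_1$ is independent of $\epsilon$. We require $C_1\epsilon\le1/100$.

**Step 2: the derivatives of $f$ are small.** By (4.3),
$$f=\mathcal T(t,\sigma+\nu,s_\nu)^{-1}\sum_k(\xi-\sigma-\nu)^kF_k(t,\sigma+\nu,s_\nu).\tag{5.2}$$
For $k<\mu$, only levels $j\ge N^2/4$ occur in $F_k$. At these levels $N|n|\le N\sqrt j\le2j$. So (4.2) and (5.1) give
$$|F_k(t,\sigma+\nu,s_\nu)|\le C^{N^2}N^L\sum_{j\ge N^2/4}C^jN^{-j+2C_1\epsilon j}\le N^{L-N^2/5}.$$
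Consequently, the part of (5.2) with $k<\mu$ is at most $N^{-N^2/6}$ on $\mathcal U\times\{|\xi-\sigma_0-\nu|\le1\}$.

The vector fields $2v\partial_y+\Delta_y\partial_v$, $2v\partial_r+\Delta_r\partial_v$ and $\Delta_r\partial_y-\Delta_y\partial_r$ are tangent to the surface (2.2). Choose two of them, $\partial_1$ and $\partial_2$, that span its tangent plane at the given point. Consider the numbers
$$\partial_\xi^{e_0}\partial_1^{e_1}\partial_2^{e_2}\theta^{e}f,\qquad e<L,\quad e_0+e_1+e_2<\mu,\tag{5.3}$$
evaluated at the given point and at $\xi=\sigma_0+\nu$. Since $\theta$ annihilates $\xi-\sigma-\nu$, the terms of (5.2) with $k\ge\mu$ contribute nothing to (5.3). By Cauchy's estimate, the numbers (5.3) are at most
$$(CL)^{L+\mu}N^{-N^2/6}\le N^{3L-N^2/6}.$$

**Step 3: they vanish.** The polynomial $h_l$ has degree $O(l)$, and the absolute values of its coefficients add up to at most $C^ll!$. So the numbers (5.3) lie in our number field and have denominators at most $L!\,C^{N^2}$. All their conjugates are at most
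$$C^{N^2}N^L\cdot L!\cdot(CL)^{L+\mu}\cdot(CN)^L.$$
The product of these two bounds is at most $N^{9L}$. Taking the norm, we see that a non-zero number (5.3) is at least $N^{-9dL}$. Since $12d\lambda<1/6$, all the numbers (5.3) vanish.

Use coordinates in which $\theta=\partial/\partial\log t$. The vanishing means that $f\in((t-t_0)^L)+\mathfrak n^\mu$, where $\mathfrak n$ is the ideal of the trajectory through our point. Put $\xi=\sigma+\nu$ in (5.2). Write $s_\nu^0$ for the value of $s_\nu$ at our point, and let $\omega=2(\sigma_0+\nu)$. Then, near $(t_0,\sigma_0+\nu,s^0_\nu)$,
$$F_0\in\big((t-t_0)^L\big)+\big(\sigma-\sigma_0-\nu,\ s-s^0_\nu(t/t_0)^\omega\big)^\mu.\tag{5.4}$$

**Step 4: return to $t=0$.** For $k<\mu/2$, put
$$g(t,s)=N^{\kappa j_*-L}\,t^{-j_*}\,\frac1{k!}(\partial_\sigma^kF_0)(t,\sigma_0+\nu,s_\nu^0s).$$
By (5.4), $g$ satisfies the vanishing hypothesis of Lemma A.1 with $c=\min(\lambda/2,\,1/(10\Lambda))$. Its coefficient of $t^js^n$ vanishes unless $n^2\le j+j_*$. By (4.2), (5.1) and Cauchy's estimate in $\sigma$, this coefficient is at most
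$$C^{j+N^2}N^{-j+2C_1\epsilon(j+j_*)}.$$
The constant $\eta$ of Lemma A.1 does not depend on $\epsilon$. Fix $\epsilon$ so small that $2C_1\epsilon j_*\le\eta N^2/2$. Then the lemma applies. After undoing the rescaling of $s$, we obtain
$$\frac1{k!}\big|F^{(k)}_{0;j_*n}(\sigma_0+\nu)\big|\le N^{L-\kappa j_*-\eta N^2},\qquad k<\mu/2,\quad0\le\nu\le\epsilon N.\tag{5.5}$$

Choose $n$ with $F_{0;j_*n}\ne0$. Put $R=EF_{0;j_*n}$ and $X=C^{N^2}N^{L-\kappa j_*}\max_{|\sigma|\le2N}|E|$. By (4.2) on the circle $|\sigma|=N+\frac14$, we have $\max_{|\sigma|\le N}|R|\le X$. Proposition 4.1(3) gives $X\prod_p\|R\|_p\le C^{N^2}$. Leibniz's rule and (5.5) give $|R^{(k)}(\sigma_0+\nu)|/k!\le XN^{-\eta N^2}$ in the same range of $k$ and $\nu$. For large $N$, this contradicts Lemma B.1, applied with a smaller $\eta$ if necessary. ∎

## 6. Special Cases

**Corollary 6.1.** *Let $u$ be a solution of (1.1), where $\mathrm ia\in\mathbb Q$ and $b$ is algebraic. Suppose that $\tau_0\ne0$, $u(\tau_0)\ne0$ and $u'(\tau_0)$ are algebraic. Then $\rho$ is rational or transcendental.*

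*Proof.* Put $t=\mathrm i\varepsilon b\tau^2/2$, $q=\varepsilon\tau u$ and $m=(\mathrm ia-1)/2$. Equation (1.1) becomes
$$\theta^2\log q=-2q-\mathrm iat/q-t^2/q^2.$$
Define $\chi=-(\theta q+t)/(2q)$ and $r=t(\chi-m)/q$. Then the equation reads $\theta\chi=q-r$. The matrix
$$A=\begin{pmatrix}\chi&1+r/z\\ z+q&-\chi+t/z\end{pmatrix}$$
is admissible for $P_1=1$ and $P_2=x-m$. It satisfies $\theta A=DB+[B,A]$ with $B=-qA_1-A_{-1}/z$, so its exponent $\sigma$ does not depend on $t$.

Consider the non-empty open set of Cauchy data for which $0<\operatorname{Re}\rho<\frac12$ and both Stokes multipliers at infinity are non-zero. On this set, [1, Theorems 3.1, 3.2 and Appendix A.1] gives the differentiable asymptotics $u\sim c\tau^{1-4\rho}$, with $c\ne0$. Hence $q,r\to0$ and $\chi\to\rho-\frac12$ as $t\to0$. Passing to the limit in $A$ on $|z|=1$, we find
$$\cos2\pi\sigma=-\cos2\pi\rho.$$
Both sides are holomorphic in the Cauchy data, so this identity holds everywhere. Thus $\sigma\equiv\frac12\pm\rho\pmod{\mathbb Z}$, and Theorem 5.1 applies. ∎

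**Remark 6.1.** The algebraic solution $u^3=\varepsilon b^2\tau/8$, for $a=0$, has $\rho=1/6$. On the other hand, the Cauchy data with non-real $\rho$ form a non-empty open set, and $\rho$ is transcendental at all its algebraic points. This set includes the solutions of [1, §6] whose poles accumulate at the origin. ■

**Corollary 6.2.** *Let $\mathsf e$ and $\mathsf q\ne0$ be algebraic, and let $\mathsf m$ be rational. Then the characteristic exponent $\nu$ of each of the equations*
$$\psi''+(\mathsf e-2\mathsf q\cos2x)\psi=0,\qquad \big((1-x^2)\psi'\big)'+\Big(\mathsf e+\mathsf q^2(1-x^2)-\frac{\mathsf m^2}{1-x^2}\Big)\psi=0$$
*is rational or transcendental.*

*Proof.* The companion system of
$$D^2\psi=\Big[y+zP_1(D)+\frac t\zeta(\alpha_2D+\beta_2+\gamma y)\Big]\psi$$
is admissible, with $r=\alpha_1\alpha_2t$. So Theorem 5.1 applies to it whenever $t\ne0$ and $y$ are algebraic.

Mathieu's equation takes this form for $z=-\mathsf q\mathrm e^{2\mathrm ix}/4$. Here $P_1=P_2=1$, $y=\mathsf e/4$, $t=\mathsf q^2/16$ and $\sigma=\nu/2$.

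In the spheroidal equation, divide $\psi$ by $\mathrm e^{\mathrm i\mathsf qx}(1-x)^{\mathsf m/2}(1+x)^{-(1+\mathsf m)/2}$, and put $z=-2\mathrm i\mathsf q(1+x)$. This gives $P_1(D)=D+\frac12$, $P_2(D)=(D-\frac12)(D-\frac12-\mathsf m)$, $t=-4\mathrm i\mathsf q$, an algebraic $y$, and $\sigma=\nu+\frac12$. ∎

**Remark 6.2.** In the instability regions of Mathieu's equation, $\operatorname{Re}\nu\in\mathbb Z$ and $\operatorname{Im}\nu\ne0$. So the growth rate $|\operatorname{Im}\nu|$ is transcendental at all algebraic points of these regions with $\mathsf q\neq0$. An example is $\psi''=(3+2\cos2x)\psi$. ■

## Appendix A. A Schwarz Lemma Along an Irrational Power

**Lemma A.1.** *Fix $t_0\ne0$, an irrational $\omega_0$, and constants $0<c\le1\le C_0$. There is $\eta=\eta(c,C_0)>0$ such that the following holds for large $N$.*

*Let $\omega\in\omega_0+\mathbb Z$ with $|\omega|\le N$. Put $\varphi(t)=(t/t_0)^\omega$, $k=\lceil cN^2\rceil$ and $\mu=\lceil cN\rceil$. Suppose that*
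$$g=\sum_{j\ge0}\ \sum_{|n|\le C_0(N+\sqrt j)}g_{jn}t^js^n,\qquad|g_{jn}|\le N^{\eta N^2-j/2},$$
*and that $g$ belongs to the ideal $\mathfrak I=((t-t_0)^k,(s-\varphi(t))^\mu)$ at $(t_0,1)$. Then $|g_{0n}|\le N^{-2\eta N^2}$ for all $n$.*

*Proof.* **Reduction to a polynomial.** Let $g_1$ be the part of $g$ with $j\ge2k$. For $|t-t_0|\le|t_0|/2$ we have $|\varphi|^{\pm1}\le C^N$. So for such $t$ and for $|s-\varphi|\le|\varphi|/2$,
$$|g_1|\le C^{N^2}N^{\eta N^2-k}.$$
Take the Taylor polynomial of $g_1$ in $s$ at $\varphi(t)$, of degree less than $\mu$. Expand it in powers of $s$, and replace each coefficient by its Taylor polynomial at $t_0$ of degree less than $k$. The result is a polynomial $g_2\equiv g_1\pmod{\mathfrak I}$ whose coefficients are at most $C^{N^2}N^{\eta N^2-k}$.

Multiply $g-g_1+g_2$ by a power of $s$ to obtain a polynomial $Q(t,s)\in\mathfrak I$. Its degree in $s$ is at most $C_2N$, where the integer $C_2$ depends only on $C_0$. For $|t|=\sqrt N$, its coefficients as a polynomial in $s$ are at most $C^{N^2}N^{\eta N^2}$.

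**An algebraic curve close to $s=\varphi(t)$.** Fix an integer $M\ge4C_2/c$. Put $\eta=c/(12M)$ and $d=\lceil N/M\rceil$. Let $W$ be the monic polynomial with roots
$$x_{li}=l\omega+i,\qquad0\le l\le M,\quad0\le i\le d.$$
For $1\le l\le M$, the distance from $l\omega$ to $\mathbb Z$ is positive and independent of $N$. So the roots are distinct, and all the numbers $|W'(x_{li})|$ lie between $C^{-N}d!^{M+1}$ and $C^Nd!^{M+1}$.

Let $|\xi|=1$. Choose the polynomial $\pi$ of degree at most $M$ for which
$$V(t,s)=\sum_{l,i}\frac{\pi(x_{li})}{W'(x_{li})}\,(t/t_0)^is^l$$
satisfies $V(0,s)=(s-\xi)^M$. By Lagrange interpolation, the coefficients of $V$ are at most $C^N$.

We have $\sum x_{li}^e/W'(x_{li})=0$ for $0\le e\le\deg W-2$. Hence $V(t,\varphi(t))$ vanishes at $t_0$ to order at least $(M+1)d$. Divide $V$ by the largest possible power of $1-t/t_0$. This preserves $V(0,s)$ and a bound $C^N$ for the coefficients, and leaves an order of vanishing at least $Md\ge N$.

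**The resultant.** Let $\mathcal R(t)$ be the resultant of $V$ and $Q$ in $s$, taken with degrees $M$ and $C_2N$. Then $|\mathcal R(0)|=|Q(0,\xi)|^M$.

Let $s_i(t)$ be the Puiseux roots of $V$ at $t_0$. Since $V(t_0,\cdot)\ne0$, the order of the leading coefficient of $V$ equals the sum of the orders of the poles of these roots. Summing over the roots that tend to 1, we therefore have $\sum\operatorname{ord}(s_i-\varphi)\ge N$ and
$$\operatorname{ord}_{t_0}\mathcal R\ge\sum\operatorname{ord}Q(t,s_i)\ge\sum\min\big(k,\ \mu\operatorname{ord}(s_i-\varphi)\big)\ge cN^2.$$
On the circle $|t|=\sqrt N$, the Sylvester determinant gives
$$|\mathcal R|\le C^{N^2}N^{M\eta N^2+dC_2N/2}\le C^{N^2}N^{M\eta N^2+cN^2/8}.$$
By the ordinary Schwarz lemma, $|\mathcal R(0)|\le C^{N^2}N^{M\eta N^2-3cN^2/8}$. Hence $|Q(0,\xi)|\le N^{-3\eta N^2}$. The same bound holds for $g_2(0,\xi)$. Thus $|g(0,\xi)|\le N^{-2\eta N^2}$ on the unit circle, and the claim follows. ∎

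## Appendix B. Approximate Zeros on an Irrational Progression

**Lemma B.1.** *Let $\sigma_0$ be an irrational algebraic number. Fix $\eta\in(0,\frac12)$, $C_0>1$ and the ratio $Y/N$. For large $N$, there is no non-zero $R\in\mathbb Q[\sigma]$ of degree at most $C_0N^2$ such that, for some $X$,*
$$\max_{|\sigma|\le N}|R|\le X,\qquad X\prod_p\|R\|_p\le C_0^{N^2},\qquad\frac{|R^{(k)}(\sigma_0+\nu)|}{k!}\le XN^{-\eta N^2}\quad(0\le k,\nu<\eta N).$$

*Proof.* Suppose that $R$ exists. Let $\|P\|_\infty$ be the geometric mean of $|P|$ on the circle $|\sigma|=N$, and put
$$\mathsf h(P)=\log\|P\|_\infty+\sum_p\log\|P\|_p.$$
This height is additive on products and vanishes on constants. By (4.4), (4.5) and the product formula,
$$\mathsf h(P)\ge-C\deg P.\tag{B.1}$$
An integer translation of $\sigma$ by at most $N$ changes $\mathsf h(P)$ by $O(\deg P)$. The hypotheses and (B.1) give $\mathsf h(R)=O(N^2)$ and $\|R\|_\infty\ge XC^{-N^2}$. Roots are counted with multiplicity below, and $J=\lceil\eta N\rceil$.

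**Many roots are close to the progression.** On the circle $|\sigma-\sigma_0-\nu|=N^{-N}$, Taylor's formula gives $|R|\le4XN^{-\eta N^2}$. By Jensen's formula,
$$\sum_{R(\alpha)=0}\log\frac{\max(N,|\alpha|)}{\max(N^{-N},|\alpha-\sigma_0-\nu|)}\ge\eta N^2\log N-O(N^2).$$
Sum this over $0\le\nu<J$. For a fixed root $\alpha$, the terms with $|\alpha-\sigma_0-\nu|\ge\frac12$ contribute $O(N)$ in total. There is at most one other term, and it is at most $2N\log N$.

Hence, for some constant $c>0$, at least $cN^2$ roots $\alpha$ lie within $N^{-cN}$ of a point $\sigma_0+\nu$ with $0\le\nu<J$. Call these roots *close*, and call $\alpha-\nu$ the *offset* of $\alpha$.

**Many offsets coincide.** Let $\hat R$ be the monic multiple of $\prod_{|i|<J}R(\sigma+i)$. Its degree $n$ and its height are $O(N^3)$. Among the ordered pairs $(\alpha,\alpha')$ of its roots, let $n_0$ be the number with $\alpha=\alpha'$, and $n_1$ the number with $0<|\alpha-\alpha'|\le2N^{-cN}$. Then $n_0\le2J(\deg R)^2=O(N^5)$.

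We estimate the non-zero rational number $\mathcal D=\prod_{\alpha\ne\alpha'}(\alpha-\alpha')$ at every place. From $|\alpha-\alpha'|\le2\max(N,|\alpha|)\max(N,|\alpha'|)/N$ we get
$$\log|\mathcal D|\le2n\log\|\hat R\|_\infty-n^2\log(N/2)-n_1cN\log N.$$
For $p>Y$, we have $\log|\mathcal D|_p\le2n\log\|\hat R\|_p$.

For $p\le Y$, consider on $\mathbb C_p$ the kernel
$$\log\max(|\alpha-\alpha'|_p,1/p)=-\log p+\int_{1/p}^\infty\mathbf 1\{|\alpha-\alpha'|_p>x\}\,\frac{dx}x.$$
It has non-positive energy on signed measures of total mass zero, because each relation $|\alpha-\alpha'|_p\le x$ is an equivalence relation. Apply this to the measure $\sum_\alpha\delta_\alpha-\frac np\sum_{x=0}^{p-1}\delta_x$. We obtain
$$\log|\mathcal D|_p\le2n\log\|\hat R\|_p+n^2\frac{\log p}p+n_0\log p.$$

Add all these inequalities, and use the product formula and (4.5). The result is
$$n_1cN\log N\le2n\,\mathsf h(\hat R)+O(n^2)+O(Nn_0)=O(N^6).$$
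A pair of close roots of $R$ with different offsets contributes at least $J$ to $n_1$, since both roots can be translated next to any $\sigma_0+\nu$ with $0\le\nu<J$. So there are only $O(N^4/\log N)$ such pairs. For large $N$, at least $cN^2/2$ close roots therefore share one offset $\alpha_0$.

**Conclusion.** Let $m$ be the primitive minimal polynomial of $\alpha_0$. Its integer translates are distinct irreducible polynomials. So $R$ is divisible by a product of at least $cN^2/2$ such translates, counted with multiplicity. By (B.1) and additivity, $\deg m=O(1)$ and $\mathsf h(m)=O(1)$.

For $p\le Y$ we have $\|m\|_p\ge p^{-\deg m/p}$. So the Mahler measure of $m$ is $N^{O(1)}$. Since $|\alpha_0-\sigma_0|\le N^{-cN}$, Liouville's inequality forces $\alpha_0=\sigma_0$.

Thus $m$ is the minimal polynomial of $\sigma_0$. Let $\varrho_p$ be the number of its roots modulo $p$. Apart from finitely many primes, $\|m\|_p=p^{-\varrho_p/p}$ for $p\le Y$. Mertens' estimate for the field $\mathbb Q(\sigma_0)$ gives $\sum_{p\le Y}\varrho_p\log p/p=\log N+O(1)$. Therefore
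$$\mathsf h(m)=(\deg m-1)\log N+O(1).$$
Since $\deg m\ge2$, this contradicts $\mathsf h(m)=O(1)$. ∎
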